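\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\D}{D_{\cP}}
\newcommand{\ud}{\,\mathrm{d}}

\title{Nearly sharp bounds for the $L_2$-discrepancy in the unit square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the minimal $L_2$-discrepancy of $N$ points in the unit square is asymptotic to $c\sqrt{\log N}$ with $c=0.12445\ldots$, and that it is at least $0.1125\sqrt{\log N}$ for every $N$.
\end{abstract}

\maketitle

\section{Introduction and main results}

The discrepancy function of an $N$-point set $\cP\subset[0,1)^d$ is
\[
 \D(x):=\#\big(\cP\cap[0,x_1)\times\cdots\times[0,x_d)\big)-Nx_1\cdots x_d ,
\]
and its norm $\|\D\|_2$ in $L_2([0,1]^d)$ is the $L_2$-discrepancy of $\cP$. Roth \cite{R} proved a lower bound of order $(\log N)^{(d-1)/2}$, and this order is best possible. To discuss the constant, put
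\[
 m_d(N):=\inf_{\#\cP=N}\|\D\|_2\,(\log N)^{-\frac{d-1}{2}}
\]
and, following \cite{HL},
\[
 \bar c_d:=\inf_{N\ge2}m_d(N),\qquad \bar a_d:=\liminf_{N\to\infty}m_d(N),\qquad \bar b_d:=\limsup_{N\to\infty}m_d(N).
\]

In the plane, the best lower bounds known to us are
\[
 \bar c_2\ge0.0515599\ldots\qquad\text{and}\qquad\bar b_2\ge0.0610739\ldots .
\]
They are due to Hinrichs and Larcher \cite{HL}, who refined the Haar function argument of \cite{HM} and asked whether $\bar a_d=\bar b_d$.

The known upper bounds involve the number
\[
 \eta:=\Big(60\sqrt5\,\log\frac{1+\sqrt5}{2}\Big)^{-1/2}=0.124455\ldots .
\]
Symmetrized Fibonacci lattices give $\bar a_2\le\sqrt2\,\eta=0.176006\ldots$, see \cite{BTY,B,HKP}. Computations for small $N$ in \cite{KW} suggested that modified lattices might do better. The number $\eta$ itself occurs for the smaller \emph{extreme} $L_2$-discrepancy, which uses all axis-parallel rectangles as test sets. It equals $\|\Phi_\cP\|_2$, where
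\[
 \Phi_\cP(x,y):=\D(x,y)-\int_0^1\D(s,y)\ud s-\int_0^1\D(x,s)\ud s+\int_{[0,1]^2}\D .
\]
If $N'<N$ are consecutive Fibonacci numbers, then the Fibonacci lattice $\cP=\{(k/N,\{kN'/N\}):0\le k<N\}$ satisfies
\begin{equation}\label{eq:fib}
 \|\Phi_\cP\|_2^2=\eta^2\log N+O(1).
\end{equation}
This follows from the formula for rational lattices in \cite{HKP}; the trigonometric sum in that formula is evaluated exactly in \cite{HN}.

We answer the question of Hinrichs and Larcher for $d=2$ and determine the limit to five decimal places.

\begin{thm}\label{thm:main}
 The sequence $m_2(N)$ converges, and
 \[
  0.124453\le\bar a_2=\bar b_2\le\eta=0.124455\ldots .
 \]
 The minimal extreme $L_2$-discrepancy, divided by $\sqrt{\log N}$, has the same limit.
\end{thm}

In particular, symmetrized Fibonacci lattices miss the optimum by a factor of at least $\sqrt2$. For the extreme discrepancy, Fibonacci lattices are asymptotically optimal up to a factor smaller than $1.00002$.

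A simpler version of the lower bound works for every $N$, and asymptotically in every dimension.

\begin{thm}\label{thm:all}
 We have
 \[
  \bar c_2\ge\frac1{2\sqrt2\,\pi}=0.112539\ldots
  \qquad\text{and}\qquad
  \bar a_d\ge\frac{1}{\sqrt{2\,(2\pi)^d\,(d-1)!}}\quad(d\ge2).
 \]
\end{thm}

The second bound exceeds the constant of \cite{HM}, as corrected in \cite{HL}, by a factor larger than $1.9\cdot1.32^d$.

Our lower bounds do not use Haar functions. They rest on the positivity argument of Cassels and Montgomery \cite{Mo}, whose heat kernel form appears in \cite{BDS}. We optimize the kernel in the manner of the linear programming bounds of Cohn, Elkies and Kumar \cite{CE,CK}. Such bounds were applied to small Fibonacci lattices in \cite{Na}. The upper bound comes from adding thin layers of points along two sides of the square.

Section~\ref{sec:2} provides some facts on the Bessel function $K_0$. Section~\ref{sec:3} reduces the theorems to four lemmas, which are proved in Section~\ref{sec:4}.

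\section{The Bessel function $K_0$}\label{sec:2}

Write $K=K_0$ for the modified Bessel function, so that
\begin{equation}\label{eq:K}
 K(\sqrt{ab})=\frac12\int_0^\infty e^{-(as+b/s)/2}\,\frac{\ud s}{s}\qquad(a,b>0).
\end{equation}
Let $\vartheta=t\,\mathrm d/\mathrm dt$ and
\[
 r(t):=\frac{tK_1(t)}{K(t)},\qquad
 w(t):=\int_1^\infty\frac{K(zt)}{K(t)}\frac{\ud z}{z^2}=1-r(t)+\frac{t}{K(t)}\int_t^\infty K .
\]
From $\vartheta K=-rK$ and $\vartheta^2K=t^2K$ we get
\begin{equation}\label{eq:ode}
 \vartheta r=r^2-t^2,\qquad \vartheta w=(1+r)w-1,
\end{equation}
and, for polynomials $p$ and $q$,
\begin{equation}\label{eq:rec}
 \vartheta\big((p+qr)K\big)=\big((\vartheta p-t^2q)+(\vartheta q-p)r\big)K .
\end{equation}
We have $K(t)=\log_+(1/t)+O(1)$. All $\vartheta^kK$ decay exponentially at infinity, and they are bounded for $k\ge1$. Our Fourier transform is $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}\ud x$.

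\begin{lem}\label{lem:FT}
 For $b,\delta>0$, the Fourier transform of $K\big(b\sqrt{(x_1^2+\delta^2)(x_2^2+\delta^2)}\big)$ is
 \[
  \frac{2\pi}{b}\,K\Big(\frac1b\sqrt{(\xi_1^2+b^2\delta^2)(\xi_2^2+b^2\delta^2)}\Big).
 \]
\end{lem}

To see this, apply \eqref{eq:K}, transform the Gaussians under the integral, and apply \eqref{eq:K} again.

We also need the following known representation, see \cite{HaM}:
\begin{equation}\label{eq:stieltjes}
 r(t)=t+\frac12-\int_0^\infty\frac{\ud\sigma(s)}{t+s},\qquad \ud\sigma(s)=\frac{\ud s}{K(s)^2+\pi^2I_0(s)^2}.
\end{equation}
It is Cauchy's formula in the plane slit along the negative axis, where $K$ has no zeros. Put $\sigma_k=\int s^k\ud\sigma(s)$. From $r(0+)=0$ and \eqref{eq:ode} we obtain $\sigma_{-1}=1/2$, $\sigma_0=1/8$ and
\begin{equation}\label{eq:moments}
 2\sigma_k=(k+1)\sigma_{k-1}+\sum_{i=0}^{k-2}\sigma_i\sigma_{k-2-i}\qquad(k\ge1).
\end{equation}

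\begin{lem}\label{lem:cm}
 The functions $r(t)/t^2$ and $w(t)$ are completely monotone on $(0,\infty)$.
\end{lem}

Indeed, $r(t)/t^2=1/t+\int (st(t+s))^{-1}\ud\sigma(s)$. Moreover, $r'$ is completely monotone by \eqref{eq:stieltjes}. Hence so is $K(zt)/K(t)=\exp(-\int_1^z r(yt)\ud y/y)$ for every $z\ge1$.

\section{Main steps of the proof}\label{sec:3}

The first step reduces the lower bound to two inequalities in one variable. For a real polynomial $P$ define
\begin{equation}\label{eq:FH}
 F:=wK+P(\vartheta)K,\qquad H:=t^{-2}rK-P(-1-\vartheta)K .
\end{equation}

\begin{lem}\label{lem:LP}
 If $F\ge0$ and $H\ge0$ on $(0,\infty)$, then
 \[
  4\pi^2\,\bar a_2^{\,2}\ge\tfrac12+P(0)-P(-1).
 \]
\end{lem}

For the bound to approach $\eta$, both $F$ and $H$ should nearly vanish at the points $2\pi k/\sqrt5$, where $k=1,4,5,9,11,\ldots$ runs through the norms of the ideals of $\mathbb Q(\sqrt5)$. The following polynomial was found by imposing approximate double zeros near the first three of these points.

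\begin{lem}\label{lem:cert}
 The functions $F$ and $H$ are nonnegative for
 \[
  P(s)=\sum_{k=0}^5\big(a_k-(2s+1)b_k\big)\Big(\frac{s(s+1)}{100}\Big)^k
 \]
 with the exact coefficients
 \[
 \begin{array}{c|rrrrrr}
  k&0&1&2&3&4&5\\\hline
  a_k&0.167224&-1.20554&2.55686&-3.41856&0.8806&-5.2261\\
  b_k&-0.055732&1.17895&-2.5842&9.39379&16.205&25.9137
 \end{array}
 \]
\end{lem}

The next lemma turns good sets for the extreme discrepancy, given for infinitely many $N$, into good sets for the usual discrepancy, for all large $N$.

\begin{lem}\label{lem:transfer}
 Suppose that for infinitely many $N$ there is an $N$-point set $\cP\subset[0,1)^2$ with $\|\Phi_\cP\|_2\le\alpha\sqrt{\log N}$. Then $\bar b_2\le\alpha$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 In Lemma~\ref{lem:cert} we have $P(0)-P(-1)=-2b_0$. So Lemma~\ref{lem:LP} gives
 \[
  \bar a_2\ge\frac{\sqrt{0.611464}}{2\pi}>0.124453 .
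 \]
 Let $a^*$ and $b^*$ be the analogues of $\bar a_2$ and $\bar b_2$ for the extreme discrepancy. Since $\Phi_\cP$ is an orthogonal projection of $\D$, we have $a^*\le\bar a_2\le\bar b_2$ and $a^*\le b^*\le\bar b_2$. Lemma~\ref{lem:transfer} gives $\bar b_2\le a^*$, so the four numbers coincide. Finally, $a^*\le\eta$ by \eqref{eq:fib}.
\end{proof}

Theorem~\ref{thm:all} corresponds to $P=0$. In this case the boundary of the cube can be handled explicitly. Let $\psi(y)=y_+^{d-1}/(d-1)!$ and let $\gamma$ be Euler's constant.

\begin{lem}\label{lem:heat}
 For $d\ge2$ there are random variables $X,Y$ with finite moments of all orders and
 \[
  \E X=\frac{d\gamma}2+1,\qquad\E Y=\frac{d\gamma}2+\frac12,\qquad\operatorname{Var}Y=\frac{d\pi^2}{8}+\frac14,
 \]
 such that every $N$-point set $\cP\subset[0,1)^d$ satisfies
 \[
  (2\pi)^d\|\D\|_2^2\ge\frac12\,\psi\Big(\log N+d\log2-d+\frac12\Big)+\frac1N\sum_{p\in\cP}L(\ell_p).
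 \]
 Here $L(\ell)=\E\psi(\ell+X)-\E\psi(\ell+Y)$ and $\ell_p=\log\big((4\pi)^{d/2}N\prod_i(1-p_i)\big)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
 Since $\ell_p\le\log N+O_d(1)$, the mean value theorem gives $L(\ell_p)=O_d((\log N)^{d-2})$. The bound for $\bar a_d$ follows.

 Now let $d=2$. We have to show that $8\pi^2\|\D\|_2^2\ge\log N$. First let $N<400$. We use $|\D(x)|\ge\operatorname{dist}(Nx_1x_2,\mathbb Z)$, the Fourier series of the squared distance, and $0<\operatorname{Si}<2$. This yields
 \[
  \|\D\|_2^2\ge\frac1{12}+\sum_{k\ge1}\frac{(-1)^k}{\pi^2k^2}\,\frac{\operatorname{Si}(2\pi kN)}{2\pi kN}\ge\frac1{12}-\frac1{29N}.
 \]
 The right side exceeds $0.066>\log(150)/(8\pi^2)$ for $N\ge2$, and it exceeds $0.083>\log(400)/(8\pi^2)$ for $N\ge150$.

 Let $N\ge400$. If fewer than $0.8N$ points lie in $[0,0.95]^2$, then $\D\le-0.055N$ on $[0.925,0.95]^2$. Hence $\|\D\|_2\ge N/800$, which suffices. Otherwise put $\mu=\ell+\gamma+1/2$. The inequalities of Jensen and Cauchy--Schwarz give
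 \[
  L(\ell)\ge\Big(\mu+\frac12\Big)_+-\frac12\Big(\mu+\sqrt{\mu^2+(\pi^2+1)/4}\Big).
 \]
 The right side is minimal at $\mu=-1/2$, where it exceeds $-0.62$. It exceeds $0.3$ for $\mu\ge3.6$, and this condition holds for all $p\in[0,0.95]^2$. Therefore
 \[
  4\pi^2\|\D\|_2^2\ge\tfrac12(\log N-0.114)+0.8\cdot0.3-0.2\cdot0.62>\tfrac12\log N.\qedhere
 \]
\end{proof}

\section{Details of the proof}\label{sec:4}

Throughout, $\lambda=\sum_{p\in\cP}\delta_p-N\ud x$ is a signed measure on the unit cube.

\begin{proof}[Proof of Lemma~\ref{lem:LP}]
 For a function $u$ of $z>0$ put
 \[
  \Lambda[u]=\int_1^\infty u(z)\frac{\ud z}{z^2}+P(z\partial_z)u\big|_{z=1}.
 \]
 Since $\int_0^1K(yt)y\ud y=t^{-2}(1-tK_1(t))$, we have
 \[
  \Lambda[K(zt)]=F(t),\qquad\Lambda[z^{-1}K(t/z)]=t^{-2}-H(t)\le t^{-2}.
 \]
 Let $n=2\pi N$. For $\rho>0$ consider the nonnegative function
 \[
  f_\rho(x)=\frac1{2\pi n}F\Big(n\sqrt{(x_1^2+\rho^2/n^2)(x_2^2+\rho^2/n^2)}\Big).
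 \]
 By Lemma~\ref{lem:FT},
 \[
  \hat f_\rho(\xi)=n^{-2}\Lambda\big[z^{-1}K(U(z))\big],\qquad U(z)=\frac1{nz}\sqrt{(\xi_1^2+\rho^2z^2)(\xi_2^2+\rho^2z^2)}.
 \]
 Both $f_\rho$ and $\hat f_\rho$ are continuous and integrable.

 We replace $U(z)$ by $U(1)/z$. This increases the integral part of $\Lambda$, because $K$ is decreasing. Put $e_i=\rho^2/(\xi_i^2+\rho^2)$. At $z=1$, each derivative of positive order of $\log(zU(z))$ with respect to $\log z$ is $O(e_1+e_2)$. Also $\vartheta^kK(t)=O(t^{-2})$ on $(0,\infty)$. By the chain rule, the differential part of $\Lambda$ changes by $O((e_1+e_2)U(1)^{-2})$. Thus
 \[
  \hat f_\rho(\xi)\le\frac{1+C(e_1+e_2)}{(\xi_1^2+\rho^2)(\xi_2^2+\rho^2)},
 \]
 where $C$ depends only on $P$. Fix $m\ge2$ and let $f=(\log m)^{-1}\int_m^{m^2}f_\rho\ud\rho/\rho$. From $\int_m^\infty\rho(\xi_i^2+\rho^2)^{-2}\ud\rho=\frac12(\xi_i^2+m^2)^{-1}$ we get
 \begin{equation}\label{eq:fhat}
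  \hat f(\xi)\le\frac{1+C/\log m}{(\xi_1^2+m^2)(\xi_2^2+m^2)}.
 \end{equation}
 The behavior of $K$ at $0$ shows that, as $N\to\infty$,
 \begin{equation}\label{eq:f0}
 \begin{aligned}
  4\pi^2Nf(0)&=\big(1+P(0)\big)\log N+O(1),\\
  4\pi^2N^2\hat f(0)&=\big(\tfrac12+P(-1)\big)\log N+O(1).
 \end{aligned}
 \end{equation}

 Fix $\chi\in C_c^\infty((0,1)^2)$ with $0\le\chi\le1$, and let
 \[
  I=\iint f(x-y)\chi(x)\chi(y)\ud\lambda(x)\ud\lambda(y).
 \]
 In the open square we have $\lambda=\partial_1\partial_2\D$, so
 \[
  \chi\lambda=\partial_1\partial_2(\chi\D)-\partial_1(\D\,\partial_2\chi)-\partial_2(\D\,\partial_1\chi)+\D\,\partial_1\partial_2\chi .
 \]
 Plancherel's theorem and \eqref{eq:fhat} now give
 \[
  I\le(1+C/\log m)(1+C_\chi/m)^2\|\D\|_2^2 .
 \]
 On the other hand, since $f\ge0$, we may drop all pairs of distinct points from $I$. With $g=\chi\cdot(f*\chi)$ this leaves
 \[
  I\ge Nf(0)\int\chi^2-N^2\int g+f(0)\int\chi^2\ud\lambda-2N\int g\ud\lambda .
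 \]
 As $\|f\|_1=\hat f(0)$, we have $\int g\le\hat f(0)\int\chi^2$ and $\|\partial_1\partial_2g\|_2\le C_\chi\hat f(0)$. Integrating the last two terms by parts and using \eqref{eq:f0}, we obtain
 \[
  I\ge\frac{\frac12+P(0)-P(-1)}{4\pi^2}\,\log N\int\chi^2-O\Big(1+\frac{\log N}{N}\|\D\|_2\Big).
 \]
 Compare the two bounds for $I$. Let first $N\to\infty$, then $m\to\infty$, and finally $\int\chi^2\to1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cert}]
 Let $g$ be $F/K$ or $H/K$. By \eqref{eq:FH} and \eqref{eq:rec},
 \[
  g=v+p+qr,
 \]
 where $v=w$ or $v=r/t^2$, respectively. Here $p$ and $q=\sum_{k=0}^5q_kt^{2k}$ are even polynomials of degree $10$, and \eqref{eq:rec} gives their coefficients as terminating decimals. By \eqref{eq:stieltjes},
 \begin{equation}\label{eq:split}
  g(t)=v(t)+T(t)-\int_0^\infty\frac{q(s)}{t+s}\ud\sigma(s),
 \end{equation}
 where
 \[
  T(t)=p(t)+\Big(t+\frac12\Big)q(t)-\int_0^\infty\frac{q(t)-q(s)}{t+s}\ud\sigma(s).
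 \]
 Since $q$ is even, $T$ is a polynomial of degree $11$. Its coefficients are rational and are determined by \eqref{eq:moments}.

 Let $(t_1,t_2,t_3)=(2.81,\,11.2,\,14)$ and
 \[
  \Pi(t)=\prod_j(t-t_j)^2,\qquad\Pi_j=\prod_{i\ne j}(t_j-t_i)^2,\qquad\kappa_j=\sum_{i\ne j}\frac2{t_j-t_i}.
 \]
 For $t>0$ different from the $t_j$, Hermite's interpolation formula reads
 \begin{equation}\label{eq:hermite}
  \frac{g(t)}{\Pi(t)}=g[t_1,t_1,t_2,t_2,t_3,t_3,t]+\sum_{j=1}^3\frac1{\Pi_j}\Big(\frac{g(t_j)}{(t-t_j)^2}+\frac{g'(t_j)-\kappa_jg(t_j)}{t-t_j}\Big).
 \end{equation}

 We estimate the divided difference by means of \eqref{eq:split}. The contribution of $v$ is nonnegative, since $v^{(6)}\ge0$ by Lemma~\ref{lem:cm}. The contribution of $T$ is the quotient of $T$ on division by $\Pi$. The division is a computation with rational numbers. The coefficients of the quotient, multiplied by $10^9$ and then rounded, are
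 \[
 \begin{array}{c|rrrrrr}
  &1&t&t^2&t^3&t^4&t^5\\\hline
  F/K&3066&2136&695.6&161.5&4.76&5.18\\
  H/K&6041&2866&808.7&173.0&5.81&5.18
 \end{array}
 \]
 So this contribution exceeds $3\cdot10^{-6}$ for all $t>0$.

 For the integral in \eqref{eq:split}, the recursions \eqref{eq:rec} and \eqref{eq:moments} give in both cases
 \[
 \begin{array}{c|cccccc}
  k&0&1&2&3&4&5\\\hline
  |q_k|\le&0.12&0.02&0.006&5\cdot10^{-4}&7\cdot10^{-6}&6\cdot10^{-9}\\
  \sigma_{2k-1}\le&0.5&0.125&0.41&3.3&47&1065
 \end{array}
 \]
 Hence its contribution has absolute value at most
 \[
  \int_0^\infty\frac{|q(s)|\ud\sigma(s)}{\Pi(-s)(t+s)}\le\frac1{\Pi(0)}\sum_{k=0}^5|q_k|\sigma_{2k-1}<\frac{0.07}{194135}<4\cdot10^{-7}.
 \]

 For the sum in \eqref{eq:hermite} we need Bessel functions only at the three nodes, since the derivatives are given by \eqref{eq:ode}. The following entries are rounded to the last digit shown. The rows for $g$ and $g'$ hold for both choices of $g$.
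 \[
 \begin{array}{c|ccc}
  t_j&2.81&11.2&14\\\hline
  r(t_j)&3.2760826&11.68971788&14.491646975\\
  w(t_j)&0.2043432&0.07392&0.06114\\
  g(t_j)&1.3\cdot10^{-5}&2.0\cdot10^{-3}&2.0\cdot10^{-3}\\
  g'(t_j)&-5\cdot10^{-6}&-9.4\cdot10^{-4}&1.7\cdot10^{-3}\\
  \kappa_j&-0.417&-0.476&0.893
 \end{array}
 \]
 We use only that $0<g(t_j)<0.003$, that $|g'(t_j)/g(t_j)-\kappa_j|<0.3$, and that $\Pi_j>550$. Completing the square in $1/(t-t_j)$ shows that each of the three summands is at least $-0.003\cdot0.3^2/(4\cdot550)>-1.3\cdot10^{-7}$.

 Altogether $g(t)/\Pi(t)>2\cdot10^{-6}$, and so $g\ge0$ on $(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
 Fix $0<\varepsilon<1$ and put $\beta=\alpha+\varepsilon$. Let $n$ be a large integer and $M=n/(1+\varepsilon)^2$. We cut a random rectangle containing about $M$ points out of a much larger set $\cP$, and then add layers below it and to its left. Constants $C$ depend only on $\alpha$, and constants $C_\varepsilon$ also on $\varepsilon$.

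 \smallskip\noindent{\bf Step 1: A random rectangle.}
 Take $\cP$ as in the hypothesis, with $N$ sufficiently large in terms of $M$ and $\varepsilon$. Extend $\Phi_\cP$ by zero to $\R^2$, and let $h=1/\log N$. Choose side lengths $\ell_1,\ell_2\le h$ with $\ell_1\ell_2=M/N$, where $\log\ell_1$ is uniform on its range. This range has length $\log(h^2N/M)\sim\log N$. Independently choose $a$ uniformly in $[20h,1-20h]^2$.

 Let $\cQ$ be the preimage of $\cP$ under $S(x)=(a_1+\ell_1x_1,a_2+\ell_2x_2)$, and let $\nu=\sum_{q\in\cQ}\delta_q-M\ud x$. For a finite signed measure $\tau$ write $\langle\tau\rangle=\int\Phi_\cP\circ S\ud\tau$. If $\tau_1,\tau_2$ are measures of total mass zero on $(-10,10)$, then
 \begin{equation}\label{eq:parts}
  \langle\tau_1\otimes\tau_2\rangle=\int\tau_1\big((x_1,\infty)\big)\,\tau_2\big((x_2,\infty)\big)\ud\nu(x).
 \end{equation}
 For a random variable $V$ write $\|V\|=(\E V^2)^{1/2}$. Extend the integration over $a$ to $\R^2$ and apply Plancherel's theorem. For every sequence of measures $\tau^{(k)}$ this gives
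 \begin{equation}\label{eq:planch}
  \sum_k\|\langle\tau^{(k)}\rangle\|^2\le\beta^2\sup_{\xi_1\xi_2\ne0}\int_0^\infty\sum_k\big|\hat\tau^{(k)}(t\xi_1,\xi_2/t)\big|^2\frac{\ud t}{t}.
 \end{equation}
 In particular,
 \begin{equation}\label{eq:one}
  \|\langle\tau_1\otimes\tau_2\rangle\|^2\le\beta^2\sup|\hat\tau_2|^2\int_0^\infty|\hat\tau_1(t)|^2\frac{\ud t}t,
 \end{equation}
 and likewise with the two factors exchanged. All of this remains true if $a$ is uniform in $[10h,1-10h]^2$. We denote that expectation by $\E'$.

 We claim that every rectangle $R\subset[-2,2]^2$ with $M|R|\le1$ satisfies
 \begin{equation}\label{eq:small}
  \|\#(\cQ\cap R)\|^2\le CM|R| .
 \end{equation}
 Choose a rectangle $R'$ of area $1/M$ with $R\subset R'\subset[-2,2]^2$. Majorize its indicator by a product of two trapezoidal functions, supported in the threefold dilate of $R'$. Then \eqref{eq:parts} and \eqref{eq:one} give $\E'\#(\cQ\cap R')^2\le C$. The rectangle $R'$ contains at least $1/(4M|R|)$ non-overlapping translates $R_i$ of $R$. Translating $a$ shows that $\E\#(\cQ\cap R)^2\le2\,\E'\#(\cQ\cap R_i)^2$. Summation over $i$ proves \eqref{eq:small}.

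 \smallskip\noindent{\bf Step 2: The centered discrepancy.}
 Let $\mathcal L$ be Lebesgue measure on $[0,1]$, and put
 \[
  Z(x,y)=\langle(\delta_x-\mathcal L)\otimes(\delta_y-\mathcal L)\rangle\qquad(0\le x,y\le1).
 \]
 Then
 \begin{equation}\label{eq:count}
  \nu\big([0,x)\times[0,y)\big)=Z(x,y)-Z(x,0)-Z(0,y)+Z(0,0).
 \end{equation}
 We show that
 \begin{equation}\label{eq:Z}
  \|Z(x,y)\|\le\beta\sqrt{\log M}+C .
 \end{equation}

 Let $\rho_j$ be the probability measure with density $2^j(1-2^j|s|)_+$. In the tensor products below, $\rho_j$ and the point mass $\delta$ are centered at $x$ in the first factor and at $y$ in the second. By \eqref{eq:one}, replacing $\mathcal L$ by $\rho_0$ in both factors changes $Z(x,y)$ by at most $C$ in norm. Let $J$ be the least integer with $2^J\ge M\log^2M$. Then
 \begin{align*}
  (\delta-\rho_0)\otimes(\delta-\rho_0)={}&\sum_{j=1}^J(\rho_j-\rho_{j-1})\otimes(\rho_{J-j}-\rho_0)\\
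  &+\sum_{j=1}^J(\rho_j-\rho_{j-1})\otimes(\delta-\rho_{J-j})+(\delta-\rho_J)\otimes(\delta-\rho_0).
 \end{align*}
 Each of the $J+1$ terms in the second line is supported in a rectangle of area at most $8\cdot2^{-J}$. By \eqref{eq:parts} and \eqref{eq:small}, each contributes at most $C/\log M$ to the norm.

 Up to a phase independent of $j$, the Fourier transform of $\rho_j$ is $c(2^{-j}\xi)$, where $c(\xi)=(\sin(\xi/2)/(\xi/2))^2$. Since $0\le c(2\xi)\le c(\xi)\le1$, the transform of the first sum has modulus at most $c(2^{-J}\xi_1)-c(\xi_1)\le1$. Finally,
 \[
  \int_0^\infty\big(c(2^{-J}t)-c(t)\big)\frac{\ud t}t=J\log2 .
 \]
 So \eqref{eq:Z} follows from \eqref{eq:planch}.

 \smallskip\noindent{\bf Step 3: Monotone corrections.}
 The layers have to cancel the last three terms in \eqref{eq:count}. Put $u_0=(\varepsilon^2M+Z(0,0))_+$ and
 \begin{align*}
  u_1(x)&=\sup_{0\le s\le x}\big(\varepsilon Ms+Z(s,0)-Z(0,0)\big),\\
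  u_2(y)&=\sup_{0\le s\le y}\big(\varepsilon Ms+Z(0,s)-Z(0,0)\big).
 \end{align*}
 The functions $u_1,u_2$ are nondecreasing and left-continuous, and they vanish at $0$. We claim that
 \begin{equation}\label{eq:u}
 \begin{gathered}
  \|u_1(x)-\varepsilon Mx-Z(x,0)+Z(0,0)\|\le C_\varepsilon,\\
  \|u_2(y)-\varepsilon My-Z(0,y)+Z(0,0)\|\le C_\varepsilon,\\
  \|u_0-\varepsilon^2M-Z(0,0)\|\le C_\varepsilon .
 \end{gathered}
 \end{equation}
 The reason is that $f\le g$ implies $\int f\ud\nu\le\int g\ud\nu+M\int(g-f)$.

 By \eqref{eq:parts}, the first difference in \eqref{eq:u} equals
 \[
  W=\sup_{0\le s\le x}\Big(\int_{[s,x)\times[0,1]}(1-z_2)\ud\nu(z)-\varepsilon M(x-s)\Big)\ge0 .
 \]
 Let $\kappa=\varepsilon/4$ and $s_k=(1+\kappa)^{-k}$. Let $\varphi_1$ be the trapezoidal function that equals $1$ on $[0,1]$ and has support $[-\kappa,1+\kappa]$. Let $\varphi_2$ be the triangular function with support $[-\kappa,1]$ and peak $\varphi_2(0)=1$. If $s_{k+1}<x-s\le s_k$, then
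 \[
  g_k(z)=\varphi_1\big((x-z_1)/s_k\big)\varphi_2(z_2)
 \]
 majorizes the integrand in $W$. The Lebesgue integral of the excess is at most $\frac12((1+\kappa)^3-1)(x-s)\le\varepsilon(x-s)$. Hence $W^2\le\sum_{k\ge0}(\int g_k\ud\nu)^2$.

 We have $|\widehat{\varphi_i'}(t)|\le C_\varepsilon\min(|t|,|t|^{-1})$. Therefore both $\sup_t\sum_k|\widehat{\varphi_1'}(s_kt)|^2$ and $\int_0^\infty|\widehat{\varphi_2'}(t)|^2\ud t/t$ are at most $C_\varepsilon$. Now \eqref{eq:parts} and \eqref{eq:planch} give $\|W\|\le C_\varepsilon$. The second bound in \eqref{eq:u} is symmetric.

 For the third, note that $Z(0,0)=\int_{[0,1]^2}(1-z_1)(1-z_2)\ud\nu$. Minorize the integrand by a product $g$ of two smooth functions supported in $(0,1)$, losing at most $\varepsilon^2$ in the Lebesgue integral. Then $\varepsilon^2M+Z(0,0)\ge\int g\ud\nu$, and $\|\int g\ud\nu\|\le C_\varepsilon$ by \eqref{eq:one}.

 \smallskip\noindent{\bf Step 4: The layers.}
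 Let $\theta$ be uniform in $[0,1)$ and independent of the previous choices. For each integer $0\le j<u_1(1)$, place a point at
 \[
  \Big(\sup\{x:u_1(x)\le j\},\ -\varepsilon+\varepsilon\{j\sqrt2+\theta\}\Big)\in[0,1)\times[-\varepsilon,0).
 \]
 Exactly $\lceil u_1(x)\rceil$ of these points have first coordinate less than $x$. The number of $j<k$ with $\{j\sqrt2+\theta\}<s$ has mean $ks$. By Parseval's identity and Davenport's estimate \cite{Da}, its variance is at most
 \[
  C\sum_{l\ge1}l^{-2}\min\big(k^2,\operatorname{dist}(l\sqrt2,\mathbb Z)^{-2}\big)\le C\log(k+2).
 \]
 Fill $[-\varepsilon,0)\times[0,1)$ in the same way, using $u_2$ and exchanging the coordinates. Fill $[-\varepsilon,0)^2$ using the function $u_0\cdot(1+x/\varepsilon)$. Add the points of $\cQ\cap[0,1)^2$.

 Let $\Delta(x,y)$ be the number of all these points in $[-\varepsilon,x)\times[-\varepsilon,y)$, minus $M(x+\varepsilon)(y+\varepsilon)$. For $x,y\ge0$, \eqref{eq:count} and \eqref{eq:u} give
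 \[
  \|\Delta(x,y)-Z(x,y)\|\le C_\varepsilon .
 \]
 Put $\omega(x)=\min(1,1+x/\varepsilon)$. For all $x,y\in[-\varepsilon,1]$, the variance bound and Jensen's inequality give
 \[
  \|\Delta(x,y)-\omega(x)\omega(y)\Delta(x_+,y_+)\|\le C\sqrt{\log M}
 \]
 once $M$ is large. The layers occupy a proportion of at most $2\varepsilon$ of $[-\varepsilon,1)^2$.

 Rescale this square to $[0,1)^2$, so that $\Delta$ becomes a counting function minus $nxy$. The number of points is $n+k$ with $k=\Delta(1,1)$. By \eqref{eq:Z} and the last two estimates, for large $n$ there is a realization with
 \[
  \|\Delta\|_2^2+\varepsilon k^2\le(\beta^2+C\varepsilon)\log n .
 \]

 If $k<0$, we add $|k|$ points arbitrarily close to $(1,1)$. If $k>0$, we delete the $k$ highest points. This changes $\Delta$ by at most $k$, and only on a strip $[0,1]\times(1-y_0,1]$ that contains at most $k$ points. Testing $\Delta$ against the product Haar function of this strip gives $ny_0^2/16\le k+\|\Delta\|_2$. So $y_0\to0$, and the change has $L_2$-norm $o(\sqrt{\log n})$. Coinciding points can be separated at arbitrarily small cost. Thus $\bar b_2^{\,2}\le\beta^2+C\varepsilon$, and we let $\varepsilon\to0$.
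\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
 After the reflection $x_i\mapsto1-x_i$ of $\cP$ and $\lambda$, the squared discrepancy of the original set is $\iint\prod_i\min(x_i,y_i)\ud\lambda(x)\ud\lambda(y)$. The heat kernel of the half-line,
 \[
  k_v(x,y)=v^{-1}\big(e^{-\pi(x-y)^2/v^2}-e^{-\pi(x+y)^2/v^2}\big),
 \]
 is nonnegative and positive semidefinite, and $\int_0^\infty k_v(x,y)\,v\ud v=2\pi\min(x,y)$. Direct integration gives
 \begin{align*}
  v\,k_v(x,x)&=1-e^{-4\pi x^2/v^2}=\Pr\big(v\le2\sqrt\pi\,x\,e^{X_1}\big),\\
  \int_0^1k_v(x,y)\ud y&\le\operatorname{erf}(\sqrt\pi\,x/v)=\Pr\big(v\le2\sqrt\pi\,x\,e^{Y_1}\big),\\
  \int_0^1\!\!\int_0^1k_v(x,y)\ud x\ud y&\ge\Big(1-\frac{3v}{2\pi}\Big)_+\ge\Pr\big(v\le2e^{-E_1}\big).
 \end{align*}
 Here $E_1$ and $e^{-2X_1}$ are standard exponential variables, and $e^{-Y_1}$ is the modulus of a centered normal variable of variance $2$. So $\E X_1=\E Y_1=\gamma/2$ and $\operatorname{Var}Y_1=\pi^2/8$.

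 Insert the integral for $\min(x_i,y_i)$ in each coordinate. By positive semidefiniteness we may restrict to the region $u:=Nv_1\cdots v_d\le1$. By nonnegativity we may then drop the pairs of distinct points. This gives
 \begin{multline*}
  (2\pi)^d\|\D\|_2^2\ge\int_{u\le1}\Big[u^2\prod_i\int_0^1\!\!\int_0^1k_{v_i}\\
  +\frac1N\sum_p\Big(u\prod_iv_ik_{v_i}(p_i,p_i)-2u^2\prod_i\int_0^1k_{v_i}(p_i,y)\ud y\Big)\Big]\prod_i\frac{\ud v_i}{v_i}.
 \end{multline*}
 For $V_1,\ldots,V_d>0$, $j=1,2$ and a standard exponential variable $E_0$, we have
 \[
  \int_{u\le1,\ v_i\le V_i}u^j\prod_i\frac{\ud v_i}{v_i}=\frac1j\,\E\psi\Big(\log(NV_1\cdots V_d)+\frac{E_0}j\Big).
 \]
 Apply this with independent copies $X_i,Y_i,E_i$ of the variables above. Each point contributes at least $L(\ell_p)/N$, with $X=\sum_{i=1}^dX_i+E_0$ and $Y=\sum_{i=1}^dY_i+E_0/2$. The first term contributes at least $\frac12\E\psi(\log(2^dN)-\sum_{i=1}^dE_i+E_0/2)$, and Jensen's inequality completes the proof.
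\end{proof}

Three questions remain open. We conjecture that $\bar a_2=\eta$, but we have not proved this. Our polynomial accounts only for the norms $1$, $4$ and $5$, and a sharp version of Lemma~\ref{lem:cert} would have to treat all norms at once. We also do not know whether $\bar c_2=\bar a_2$. Finally, the equality $\bar a_d=\bar b_d$ is undecided for $d\ge3$. There the boundary terms in \eqref{eq:count} depend on several variables, and a running maximum no longer suffices to construct the layers.

\end{document}
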